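\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Li}{\mathcal{L}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tF}{\widetilde{F}}
\newcommand{\tf}{\tilde{f}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Pic}{Pic}

\newtheorem{problem}{\sc Problem}
\newtheorem{question}{\sc Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{Endomorphisms of K\"ahler manifolds and torus fibrations}
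\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a compact K\"ahler manifold with pseudo-effective canonical bundle and a non-invertible surjective endomorphism has a finite \'etale cover which is a smooth family of complex tori. In the projective case the cover can be taken to be an abelian scheme, which answers a question of Fujimoto in every dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact connected K\"ahler manifold. By an endomorphism of $X$ we mean a surjective holomorphic map $f:X\to X$, and we call it nontrivial if its degree is greater than one. The canonical bundle $K_X$ is pseudo-effective if its first Chern class contains a closed positive current. This holds whenever the Kodaira dimension $\kappa(X)$ is nonnegative, and it is equivalent to $X$ not being covered by rational curves (\cite{bdpp} for projective $X$, \cite{ou} in general).

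The basic examples of nontrivial endomorphisms on such manifolds are the maps $x\mapsto kx$, $k\geq 2$, of a complex torus. The same formula makes sense on the total space of an abelian scheme, that is, a smooth projective family of abelian varieties with a section. The fibers may vary, as they do for the universal families over compact Shimura curves, so these examples need not become products on a finite cover. Fujimoto asked whether there are essentially no other manifolds to consider \cite{fu}, \cite{fn}:

\begin{question}\label{q}
Let $X$ be a projective manifold with $\kappa(X)\geq 0$ which has a nontrivial endomorphism. Is some finite \'etale cover of $X$ an abelian scheme over a projective manifold of smaller dimension?
\end{question}

Our main result is an affirmative answer. It holds under weaker hypotheses, and it describes the endomorphism as well.

\begin{theorem}\label{teo}
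Let $X$ be a compact K\"ahler manifold with $K_X$ pseudo-effective, and let $f$ be a nontrivial endomorphism of $X$. Then there are a finite \'etale Galois cover $X'\to X$, a lift $f':X'\to X'$ of $f$, a holomorphic submersion $p:X'\to W$ onto a compact K\"ahler manifold, and an automorphism $h$ of $W$, such that every fiber of $p$ is a complex torus of positive dimension and
$$
p\circ f'=h\circ p .
$$
If $X$ is projective, then $W$ can be taken projective and $p$ an abelian scheme.
\end{theorem}

Here $W$ may be a point. Recall that $X$ is special in the sense of Campana if for no $q>0$ does $\Omega_X^q$ contain a rank one subsheaf of Kodaira dimension $q$. Manifolds with $\kappa(X)=0$ are special \cite[Theorem 5.1]{ca}. For special manifolds the fibration and the dynamics both split:

\begin{cor}\label{cor}
Suppose in addition that $X$ is special. Then $X$ has a finite \'etale cover $T\times W'$, with $T$ a complex torus of positive dimension, on which $f$ lifts to the product of an isogeny of $T$ and an automorphism of $W'$.
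\end{cor}

The theorem rests on the next proposition, which says that a single K\"ahler metric descends along all the iterates of $f$.

\begin{prop}\label{metric}
Let $X$ be a compact K\"ahler manifold with $K_X$ pseudo-effective, and let $f$ be an endomorphism of $X$. Then there is a K\"ahler form $\omega$ on $X$ which, for every $m\geq 1$, is the pull-back by $f^m$ of a K\"ahler form.
\end{prop}

Question \ref{q} was answered up to dimension three by Fujimoto \cite{fu} and Fujimoto--Nakayama \cite{fn}, using the minimal model program. H\"oring and Peternell \cite{hp} treated non-algebraic K\"ahler threefolds. In higher dimension, Nakayama and Zhang \cite{nz} reduced \'etale endomorphisms to certain building blocks, assuming the existence of good minimal models; as they point out, it is difficult to recover $X$ and $f$ from these blocks. Structure theorems in all dimensions were known under extra assumptions on $f$: see Fakhruddin \cite{fa} when $f$ is polarized, and van Limbeek \cite{vl} when all the iterates of $f$ are Galois coverings. We assume nothing about $f$ except that its degree exceeds one, and we use neither minimal models nor abundance.

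The idea of passing from a general point to all points by invariance comes from the work of F. and J. Rodriguez Hertz on cohomology free flows \cite{rr}, and our argument has some further resemblance to theirs. They correct a map to a torus by the solution of a cohomological equation, so that it carries the flow to a linear one. Invariance then spreads maximal rank from one point to all points, and the map is a fibration. For us the flow is replaced by the union of the deck groups of the iterates of $f$, acting on the universal cover. The cohomological equation is \eqref{cohom} below, and its transfer function is supplied by the complex Monge--Amp\`ere equation. The outcome is again a map that carries the action to translations. Its nondegeneracy is checked at one general point and then holds everywhere, so no degenerate fiber ever has to be analyzed. The idea of closing up the union of the deck groups to a Lie group is due to van Limbeek \cite{vl}, in the Galois case, where this union acts on $X$ itself. Lie groups of isometries of universal covers are studied in general by Farb and Weinberger \cite{fw}.

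The last section contains an example showing the role of the hypothesis on $K_X$, and some problems.

\section{Proof of proposition \ref{metric}}

We shall use the following theorem of Ko{\l}odziej \cite{ko}; for uniqueness in this form see B{\l}ocki \cite{bl}.

\begin{theorem}\label{MA}
Let $(M,\omega_0)$ be a compact connected K\"ahler manifold of dimension $n$, and let $\mu$ be a positive measure with bounded density and total mass $\int_M\omega_0^n$. Then there is a bounded $\omega_0$-plurisubharmonic function $u$ with $(\omega_0+dd^cu)^n=\mu$. It is unique up to an additive constant.
\end{theorem}

Call a measure on a complex manifold {\em admissible} if in every holomorphic chart it is $e^{\psi}$ times Lebesgue measure, with $\psi$ plurisubharmonic and locally integrable. Such a measure has locally bounded density. We treat it as a form of top degree, so that it can be pulled back by local biholomorphisms. The first assertion of the next lemma is well known (compare \cite[Lemma 2.3]{fu}).

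\begin{lemma}\label{measure}
Let $M$ be a compact connected K\"ahler manifold with $K_M$ pseudo-effective, and let $f$ be an endomorphism of $M$ of degree $d$. Then $f$ is a finite \'etale covering, and there is an admissible measure $\mu$ with $f^*\mu=d\,\mu$.
\end{lemma}

\begin{proof}
If $R$ is the ramification divisor of $f$, then
$$
K_M=(f^m)^*K_M+\sum_{i=0}^{m-1}(f^i)^*R .
$$
Take degrees with respect to a K\"ahler form. The first term on the right is pseudo-effective, so its degree is nonnegative. The degrees of nonzero effective divisors have a positive lower bound, by Lelong's inequality. Letting $m\to\infty$ we get $R=0$, so $f$ is \'etale.

Admissible measures are the same as singular hermitian metrics on $K_M$ with positive curvature current. By the $dd^c$-lemma, each closed positive current in $c_1(K_M)$ is the curvature of an admissible measure, unique up to a constant factor. These currents form a nonempty compact convex set, on which $f^*$ acts continuously and affinely because $f^*K_M=K_M$. The Markov--Kakutani theorem gives a fixed current. For a corresponding measure $\mu$, the measure $f^*\mu$ is a constant multiple of $\mu$, and comparing total masses shows that the constant is $d$.
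\end{proof}

Now let $X$ and $f$ be as in the proposition, and put $n=\dim X$, $d=\deg f$. Let $\pi:\tX\to X$ be the universal covering, $\Gamma$ its deck group, and $\tf$ a lift of $f$. Since $f$ is \'etale, $\tf$ is a biholomorphism of $\tX$, and $f^m\circ\pi$ is also a universal covering of $X$. Its deck group is $\Lambda_m=\tf^{-m}\Gamma\tf^m$. We have
$$
\Gamma=\Lambda_0\subset\Lambda_1\subset\Lambda_2\subset\cdots,\qquad [\Lambda_{m+1}:\Lambda_m]=d .
$$
Let $\Lambda=\bigcup_m\Lambda_m$, and let $G$ be the closure of $\Lambda$ in the group $\Aut(\tX)$ of biholomorphisms, with the compact-open topology. These two groups do not depend on the lift, and they do not change if $f$ is replaced by an iterate. Functions and forms on $X$ will be identified with their lifts by $\pi$.

\begin{lemma}\label{lie}
$G$ is a Lie group acting smoothly and properly on $\tX$, and $\Gamma$ is a discrete cocompact subgroup of $G$.
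\end{lemma}

\begin{proof}
Fix a K\"ahler form $\omega_0$ on $X$. Take $\mu$ from lemma \ref{measure}, with mass $\int_X\omega_0^n$, and take $u$ from theorem \ref{MA}.

Let $\gamma\in\Lambda_m$. The group $\Gamma\cap\gamma^{-1}\Gamma\gamma$ has finite index in $\Gamma$, so the quotient $Z$ of $\tX$ by this group is a compact K\"ahler manifold. The maps $\pi$ and $\pi\circ\gamma$ induce coverings $q_1,q_2:Z\to X$ with $f^m\circ q_1=f^m\circ q_2$. The map $(f^m)^*$ is injective on $H^2(X,\R)$, hence surjective, and so $q_1^*[\omega_0]=q_2^*[\omega_0]$. Thus $q_2^*\omega_0=q_1^*\omega_0+dd^c\phi_\gamma$ for a smooth function $\phi_\gamma$ on $Z$. Since $\mu=d^{-m}(f^m)^*\mu$, we also have $q_1^*\mu=q_2^*\mu$. Therefore $u\circ q_1$ and $\phi_\gamma+u\circ q_2$ are two bounded solutions $v$ of
$$
(q_1^*\omega_0+dd^cv)^n=q_1^*\mu ,
$$
and they differ by a constant, which we absorb in $\phi_\gamma$. On $\tX$ this reads
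\begin{equation}\label{cohom}
\gamma^*\omega_0-\omega_0=dd^c\phi_\gamma,\qquad \phi_\gamma=u-u\circ\gamma .
\end{equation}
So the cocycle $\phi_\gamma$ is a coboundary with a bounded transfer function. In particular $|\phi_\gamma|\leq 2\|u\|_\infty$ for all $\gamma\in\Lambda$.

We claim that the elements of $\Lambda$ are uniformly Lipschitz for $\omega_0$, and we prove it by Brody's rescaling \cite{br}. For each $\gamma$ the function $\|d\gamma\|$ descends to $Z$, so it attains its maximum. Suppose that for a sequence $\gamma_j$ these maxima $C_j$ tend to infinity. As $X$ is compact, there are holomorphic maps $\delta_j$ from the unit disc to $\tX$, with uniformly bounded derivatives, such that $\|(\gamma_j\circ\delta_j)'(0)\|\geq\varepsilon C_j$ for a fixed $\varepsilon>0$. The maps
$$
e_j(z)=\pi\bigl(\gamma_j(\delta_j(z/C_j))\bigr),\qquad |z|<C_j ,
$$
have uniformly bounded derivatives. A subsequence converges to a holomorphic map $e:\C\to X$ with $e'(0)\neq0$.

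Take a smooth $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For $r>1$ put $\chi_r(z)=\chi(\log|z|/\log r)$, so that $\int_\C|dd^c\chi_r|=O(1/\log r)$. By \eqref{cohom} and integration by parts,
$$
\int_\C\chi_r\,e_j^*\omega_0\leq O(r^2/C_j^2)+2\|u\|_\infty\int_\C|dd^c\chi_r| .
$$
Let $j\to\infty$ and then $r\to\infty$. We find that $e^*\omega_0$ vanishes on the unit disc, which contradicts $e'(0)\neq 0$. The claim follows.

By the claim and the Arzel\`a--Ascoli theorem, applied to the maps and to their inverses, the set $\{g\in G: gK\cap K\neq\emptyset\}$ is compact for every compact $K\subset\tX$. So $G$ is locally compact and acts properly. A locally compact group of biholomorphisms of a connected manifold is a Lie group acting smoothly \cite{bm}. Finally $\Gamma$ is discrete, and it is cocompact in $G$ because it acts cocompactly on $\tX$ and $G$ acts properly.
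\end{proof}

\begin{proof}[Proof of proposition \ref{metric}]
By lemma \ref{lie}, the compact manifold $\Gamma\backslash G$ has a probability measure invariant under right translations. The form $g^*\omega_0$ depends only on the coset $\Gamma g$, so
$$
\omega=\int_{\Gamma\backslash G}g^*\omega_0\;dg
$$
is a $G$-invariant K\"ahler form on $\tX$. Being invariant under $\Lambda_m$, it descends along $f^m\circ\pi$ for every $m\geq0$.
\end{proof}

\section{Proof of theorem \ref{teo}}

We keep the notation of the previous section, with $d>1$, and $\omega$ is the $G$-invariant K\"ahler form. We need the following known facts.

\begin{theorem}\label{known}
Let $M$ be a compact connected K\"ahler manifold.
\begin{enumerate}
\item There is a meromorphic fibration $c$ of $M$, called the core, which restricts on a dense Zariski open set $U\subset M$ to a proper submersion with connected fibers, and whose very general fiber is special. It is constant if $M$ is special \cite[Theorem 3.3]{ca}.
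\item Every endomorphism of $M$ has an iterate $f^r$, $r\geq 1$, with $c\circ f^r=c$ \cite[Th\'eor\`eme 6.1]{ac}.
\item If $M$ is special, every finite dimensional complex linear representation of $\pi_1(M)$ has virtually abelian image \cite[Theorem 7.8]{ca}; see also \cite{cce}.
\item If $M$ is not covered by rational curves, in particular if $K_M$ is pseudo-effective, then the identity component $\Aut^0(M)$ is a compact complex torus \cite{fk}, \cite{li}.
\end{enumerate}
\end{theorem}

For a finitely generated group $\Delta$, we write $\Delta(k)$ for the intersection of its subgroups of index at most $k$. It has finite index, and every endomorphism of $\Delta$ maps it into itself.

We also need two lemmas. Let $V$ be a real vector space with a lattice $V_\Z$, and let $\Phi\in GL(V)$ satisfy $\Phi V_\Z\subset V_\Z$. The eigenvalues of $\Phi$ are algebraic integers. Separating those that are units from those that are not gives a $\Phi$-invariant decomposition $V=V^1\oplus V^+$, with the units in $V^1$. Both summands are rational, and both are preserved by every linear map commuting with $\Phi$.

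\begin{lemma}\label{dense}
The closure of $\bigcup_m\Phi^{-m}V_\Z$ is $V^++V_\Z$.
\end{lemma}

\begin{proof}
The linear forms that take integer values on this union make up the group $E=\bigcap_m(\Phi^t)^mV_\Z^*$. Since $\Phi^tE=E$, the eigenvalues of $\Phi^t$ on $E$ are units, so $E$ vanishes on $V^+$. Conversely, $\Phi^t$ has determinant $\pm1$ on the group of integral forms vanishing on $V^+$. Hence it maps this group onto itself, and the group is contained in $E$. The lemma follows by Pontryagin duality.
\end{proof}

By a holomorphic vector field we mean a real vector field whose flow is holomorphic, and $J$ denotes the complex structure. It is classical that a compact K\"ahler manifold with a nonzero Hamiltonian holomorphic vector field is covered by rational curves. The second lemma is a version of this for fields which are defined only up to monodromy.

\begin{lemma}\label{flux}
Let $(M,\omega)$ be a connected K\"ahler manifold with an admissible measure $\mu$. Let $\Delta$ be a group of biholomorphisms preserving $\omega$ and $\mu$, acting freely, properly discontinuously and cocompactly. Let $\xi_1,\dots,\xi_k$, $k\geq1$, be commuting holomorphic vector fields which preserve $\mu$ and are linearly independent over $\R$ at some point. Suppose that $\Delta$ preserves their real span $\fc$ and acts on it with determinant one. Then there is no map $H:M\to\fc^*$ such that
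$$
d\langle H,\xi\rangle=\iota_\xi\omega,\qquad
\langle H\circ\gamma,\gamma_*\xi\rangle=\langle H,\xi\rangle
\qquad(\xi\in\fc,\ \gamma\in\Delta).
$$
\end{lemma}

\begin{proof}
Suppose that $H$ exists. Put $H_j=\langle H,\xi_j\rangle$ and $D_i=J\xi_i$, and write $\Li_i$ for the Lie derivative along $D_i$. The fields $D_i$ commute, and
$$
a_{ij}=D_iH_j=\omega(\xi_j,J\xi_i)
$$
is the Gram matrix of the $\xi_i$. It is positive definite on an open set $\Omega$ whose complement is a proper real analytic subset, hence a null set. Its matrix of cofactors $A^{ij}$ (equal to $1$ if $k=1$) is positive semidefinite everywhere and positive definite on $\Omega$. As for any Jacobian matrix taken along commuting fields, we have Piola's identity
\begin{equation}\label{piola}
\sum_iD_iA^{ij}=0 .
\end{equation}
Because of the condition on the determinant, the vector field and the current
$$
\Xi=\sum_{i,j}A^{ij}H_jD_i,\qquad \Theta=\sum_{i,j}A^{ij}\,\iota_{D_i}\Li_j\mu
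$$
are $\Delta$-invariant, so they descend to the compact manifold $M/\Delta$.

We first show that each $D=J\xi$, $\xi\in\fc$, preserves $\mu$. Let $\theta_{s+it}$ be the local flow of $\xi$ for time $s$ followed by that of $D$ for time $t$. Then $\theta_z(x)$ is holomorphic in $(z,x)$. In a chart, $\theta_z^*\mu$ has density $e^{w(z,x)}$, where
$$
w(z,x)=\psi(\theta_z(x))+\log|\det{}_{\C}\,d_x\theta_z|^2
$$
is plurisubharmonic. Since $\xi$ preserves $\mu$, and plurisubharmonic functions that agree almost everywhere are equal, $w$ does not depend on $s$. So for each $x$ it is convex in $t$, or identically $-\infty$. Consequently
\begin{equation}\label{convex}
e^{w(it,x)}+e^{w(-it,x)}\geq 2e^{(w(it,x)+w(-it,x))/2}\geq 2e^{w(0,x)} ,
\end{equation}
and letting $t\to0$ gives $\Li_D\Li_D\mu\geq0$. Thus $(\Li_i\Li_j\mu)$ is a positive semidefinite matrix of measures.

By \eqref{piola}, $d\Theta=\sum A^{ij}\Li_i\Li_j\mu$. This is a positive measure on $M/\Delta$ which is exact, so it is zero. Hence all the $\Li_i\Li_j\mu$ vanish on $\Omega$. Near a point of $\Omega$, then, $\theta_{it}^*\mu$ is an affine function of $t$ for small $t$. So both inequalities in \eqref{convex} are equalities for almost every $x$, which forces $w(it,x)=w(0,x)$. Therefore $\Li_D\mu=0$ on $\Omega$. The function $e^\psi$ is plurisubharmonic, so its first derivatives are locally integrable, and $\Li_D\mu$ has a locally integrable density. It follows that $\Li_D\mu=0$ on all of $M$.

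Using this and \eqref{piola} once more, we get
$$
d(\iota_\Xi\mu)=\sum_{i,j}\Li_i\bigl(A^{ij}H_j\,\mu\bigr)=\sum_{i,j}A^{ij}a_{ij}\,\mu=k\det(a_{ij})\,\mu .
$$
The left side has integral zero over $M/\Delta$, while the right side has positive integral. This is a contradiction.
\end{proof}

Let $N$ be the identity component of $G$, and put $L=\Gamma\cap N$. We regard the Lie algebra $\fn$ of $N$ as a space of holomorphic vector fields on $\tX$, so that $\Ad(g)=g_*$. Write $\Phi$ both for the automorphism $g\mapsto\tf g\tf^{-1}$ of $G$ and for the map $\tf_*$ on vector fields. Notice that $\Phi\Lambda_{m+1}=\Lambda_m$, so $\Phi\Gamma$ has index $d$ in $\Gamma$.

\medskip
\noindent{\em Step 1. The group $N$ carries the whole degree.}
Since $\Gamma$ is cocompact and $N$ is open and normal, $\Gamma N$ is a subgroup of finite index in $G$, and $L$ is a cocompact lattice in $N$. As $\Lambda$ is dense, $\Lambda_mN=G$ for some $m$. Applying $\Phi^m$ and $\Phi^{m+1}$ we get $G=\Gamma N=(\Phi\Gamma)N$. Hence $\Gamma=(\Phi\Gamma)L$, and
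\begin{equation}\label{index}
[L:\Phi L]=d,\qquad \bigcup_m\Phi^{-m}L=\Lambda\cap N\ \text{ is dense in } N .
\end{equation}
In particular $N$ is not trivial.

In steps 2--5 we prove that $N$ is abelian and that its orbits are complex submanifolds. These statements concern only $G$. So during these steps we may replace $f$ by an iterate, and we assume that $c\circ f=c$, where $c$ is the core of $X$.

\medskip
\noindent{\em Step 2. The group $N$ is nilpotent.}
Let $U$ be as in theorem \ref{known}. Almost every $x_0\in\tX$ has the following properties: $\pi(x_0)$ lies in $U$ but not in $f(X\setminus U)$, the local weight $\psi$ of $\mu$ is finite at $\pi(x_0)$, and the fiber $F$ of $c$ through $\pi(x_0)$ is special. Fix such a point. Then $K_F=K_X|_F$ is pseudo-effective, since $\psi$ can be restricted to $F$.

Each component of $f^{-1}(F)$ covers $F$, so it meets $U$ and has the same dimension as $F$. By $c\circ f=c$ it must be $F$. Thus $f^{-1}(F)=F$, and $f|_F$ is an endomorphism of degree $d$. The closed set $\pi^{-1}(F)=(f^m\circ\pi)^{-1}(F)$ is invariant under $\Lambda$, hence under $G$. So its component $\tF$ through $x_0$ is $N$-invariant.

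Let $\Delta$ be the stabilizer of $\tF$ in $\Gamma$. It is a quotient of $\pi_1(F)$, and it contains $L$. We choose the lift $\tf$ so that it preserves $\tF$. Then $\Phi\Delta$ is a subgroup of index $d$ in $\Delta$.

By theorem \ref{known}(3), $\Ad(\Delta)$ is virtually abelian. So there is $k\geq1$ such that $\Ad(g_1)^k$ and $\Ad(g_2)^k$ commute for all $g_1,g_2\in L$. The same identity holds in each of the increasing groups $\Phi^{-m}L$, and so in $N$, by \eqref{index}. Since the $k$-th powers fill a neighborhood of the identity, $\Ad(N)$ is abelian. Thus $N$ is nilpotent of class at most two.

The stabilizer in $N$ of a point of $\tX$ is compact, so it lies in the unique maximal compact subgroup of $N$, which is a torus. This torus has countably many nontrivial subtori, and the fixed set of each is a proper analytic subset of $\tX$. Hence almost every point has finite stabilizer. From now on we take $x_0$ with this further property, so that $\xi\mapsto\xi(x_0)$ is injective on $\fn$.

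\medskip
\noindent{\em Step 3. No eigenvalue of $\Phi$ on $\fn$ is a unit.}
Let $\widetilde L$ be the preimage of $L$ in the universal cover $\widetilde N$ of $N$. By Malcev's theory \cite[Chapter II]{ra}, $\log\widetilde L$ generates a lattice $\fn_\Z$ of $\fn$, and the center $\fz$ and the ideal $[\fn,\fn]$ are rational with respect to it. The group $\Ad(\Gamma)$ preserves $\fn_\Z$, and $\Phi\fn_\Z\subset\fn_\Z$.

By \eqref{index}, $\bigcup_m\Phi^{-m}\widetilde L$ is dense in $\widetilde N$. Lemma \ref{dense} then shows that no eigenvalue of $\Phi$ on $\fn/[\fn,\fn]$ is a unit. The eigenvalues on $[\fn,\fn]$ are products of these algebraic integers, so they are not units either.

\medskip
\noindent{\em Step 4. The fields with finite monodromy form a complex space.}
Let $\fa\subset\fn$ be the subspace of fields with finite $\Ad(\Delta)$-orbit. For large $k$ it is the fixed space of $\Delta'=\Delta(k)$, so it is rational. It lies in $\fz$, because it is fixed by the lattice $L\cap\Delta'$ of the nilpotent group $N$. It is $\Phi$-invariant, because $\Phi\Delta'$ has finite index in $\Delta$.

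The manifold $F'=\tF/\Delta'$ is a finite \'etale cover of $F$, and $\tf$ induces an \'etale endomorphism $f_1$ of it. Let $\fh$ be the space of holomorphic vector fields on $F'$, that is, of $\Delta'$-invariant holomorphic fields on $\tF$. By theorem \ref{known}(4), $\Aut^0(F')=\fh/\fh_\Z$ for a lattice $\fh_\Z$. Pull-back by $f_1$ is injective on $\fh$, hence bijective, and its inverse is $\Phi$. On $F'$ we have
\begin{equation}\label{equiv}
f_1\circ\exp(\xi)=\exp(\Phi\xi)\circ f_1\qquad(\xi\in\fh),
\end{equation}
which gives $\Phi\fh_\Z\subset\fh_\Z$. Since $\Phi$ commutes with $J$, the subspace $\fh^+$ is complex.

Restriction to $\tF$ is injective on $\fn$, and $\fa$ consists of the fields whose restriction lies in $\fh$. We claim that
\begin{equation}\label{complex}
\fa|_{\tF}=\fh^+ .
\end{equation}
Step 3 gives $\fa|_{\tF}\subset\fh^+$. For the other inclusion, consider the stabilizer of $\tF$ in $G$, which is an open subgroup, and let $S$ be its image in $\Aut(\tF)$. As $G$ acts properly, this restriction homomorphism is a proper map. So $S$ is closed, and it is a Lie group with Lie algebra $\fn|_{\tF}$.

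For $\xi\in\fh$, let $e^\xi$ be its time-one map on $\tF$. If $\xi\in\Phi^{-m}\fh_\Z$, then \eqref{equiv} gives $f^m\circ\pi\circ e^\xi=f^m\circ\pi$ on $\tF$. By uniqueness of lifts, $e^\xi$ is the restriction of an element of $\Lambda_m$, and so $e^\xi\in S$. By lemma \ref{dense}, $e^{\xi}\in S$ for all $\xi\in\fh^+$. Thus each $\xi\in\fh^+$ generates a one-parameter subgroup of $S$, and so it lies in $\fn|_{\tF}\cap\fh=\fa|_{\tF}$. This proves \eqref{complex}.

\medskip
\noindent{\em Step 5. All fields in $\fn$ have finite monodromy along $F$.}
For $\xi\in\fn$ the form $\iota_\xi\omega$ is closed. If $\eta\in\fz$, this form is also invariant under $\eta$. By Cartan's formula, the function
$$
\sigma(\xi,\eta)=\omega(\xi,\eta)
$$
is then constant on $\tX$. The pairing $\sigma$ is $\Ad(G)$-invariant, so it vanishes on $[\fn,\fn]\times\fz$. Evaluating at $x_0$ and using \eqref{complex}, we see that it is nondegenerate on $\fa$. Therefore
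$$
\fb=\{\xi\in\fn:\ \sigma(\xi,\fa)=0\}
$$
is a $\Delta$-invariant ideal, and $\fn=\fa\oplus\fb$.

Suppose that $\fb\neq0$. As $\fn$ is nilpotent, $\fc=\fb\cap\fz$ is not zero. It is isomorphic to $\fz/\fa$, so $\Delta$ acts on it with determinant $\pm1$. By the definition of $\fa$, no subgroup of finite index in $\Delta$ fixes a nonzero vector of $\fc$.

Since $\tX$ is simply connected, there is a map $H:\tX\to\fc^*$ with $d\langle H,\xi\rangle=\iota_\xi\omega$. For $\gamma\in\Delta$ we have $H\circ\gamma=\alpha(\gamma)\circ H$, where $\alpha$ is an affine action of $\Delta$ on $\fc^*$ whose linear part is dual to the action on $\fc$. Regard $\alpha$ as a linear representation on $\fc^*\oplus\R$. By theorem \ref{known}(3), there is a subgroup $\Delta''$ of finite index in $\Delta$ such that $\alpha(\Delta'')$ is abelian and has determinant one. The trivial character of $\Delta''$ does not occur in $\fc\otimes\C$, hence it does not occur in $\fc^*\otimes\C$. So its generalized eigenspace in $\fc^*\oplus\R$ is a line transverse to $\fc^*$. In other words, $\alpha(\Delta'')$ has a fixed point in $\fc^*$. Subtracting this point from $H$, we make $H$ equivariant for the linear action of $\Delta''$.

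Lemma \ref{measure}, applied to $f|_F$, gives an admissible measure $\mu_F$ on $F$. Its lift to $\pi^{-1}(F)$ equals $d^{-m}(f^m\circ\pi)^*\mu_F$ for every $m$. So the lift is invariant under $\Lambda$, and by continuity under $G$. Now $\tF$, $\mu_F$, $\Delta''$, $\fc$ and $H|_{\tF}$ contradict lemma \ref{flux}.

We conclude that $\fn=\fa$. Hence $N$ is abelian and $\sigma$ is a nondegenerate form on $\fn$. Because $\sigma$ is constant, the evaluation $\fn\to T_x\tX$ is injective at {\em every} point $x$, and its images form a subbundle $\mathcal V$ of $T\tX$. By \eqref{complex}, $\mathcal V_{x_0}$ is a complex subspace. This holds for almost every $x_0$, so $\mathcal V$ is a complex subbundle.

\medskip
\noindent{\em Step 6. The fibration.}
We return to the original $f$. The $\fn$-valued $1$-form $\vartheta$ on $\tX$ defined by
$$
\sigma(\vartheta(v),\eta)=\omega(v,\eta)\qquad(\eta\in\fn)
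$$
is closed. Let $P:\tX\to\fn$ be a primitive. We have $\vartheta(\xi)=\xi$ for $\xi\in\fn$, and $\gamma^*\vartheta=\Ad(\gamma)\vartheta$ for $\gamma\in\Gamma$. Hence
$$
P(\exp(\xi)x)=P(x)+\xi,\qquad P\circ\gamma=\Ad(\gamma)P+\tau(\gamma),
$$
where $\tau:\Gamma\to\fn$ is a cocycle. The first equation says that $P$ carries the action of $N$ to translations. It shows that $\exp:\fn\to N$ is an isomorphism, by which we identify the two, and that $\tX$ is diffeomorphic to $N\times Y$, where $Y=P^{-1}(0)$. In particular $Y$ is connected and simply connected.

The kernel of $dP$ is the $\omega$-orthogonal of $\mathcal V$, so it is complex and $Y$ is a complex submanifold. The projection $x\mapsto\exp(-P(x))x$ from $\tX$ onto $Y$ is a holomorphic submersion, because its derivative vanishes on $\mathcal V$ and is a complex linear isomorphism on $\ker dP$. The group $\Gamma/L$ acts on $Y\cong\tX/N$ by the holomorphic isometries $y\mapsto\exp(-\tau(\gamma))\gamma y$. This action is cocompact. It is properly discontinuous, since $G$ acts properly on $\tX$ and $N$ is open in $G$.

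We now pass to a subgroup that acts freely. A cocycle $\Gamma\to\fn$ is determined by its values on a finite set of generators. The conditions for these values to define a cocycle which is the identity on $L$ are affine equations with rational coefficients, in a basis of $L$. They have the real solution $\tau$, so they have a rational solution $\tau'$. It takes values in $\frac1sL$ for some integer $s\geq1$. Then
$$
\Gamma_1=\{\gamma\in\Gamma:\ \tau'(\gamma)\in L,\ \ \Ad(\gamma)\text{ is trivial on }L/3L\}
$$
is a subgroup of finite index in $\Gamma$ containing $L$.

Suppose that the class of $\gamma\in\Gamma_1$ in $\Gamma/L$ fixes $y\in Y$. Multiplying by an element of $L$, we may assume that $\tau'(\gamma)=0$. Some power $\gamma^j$, $j\geq1$, lies in $L$, and $\tau'(\gamma^j)=0$, so $\gamma^j=1$. By Minkowski's lemma, an integral matrix of finite order which is trivial modulo $3$ is the identity, so $\Ad(\gamma)=1$. Then $j\tau(\gamma)=\tau(\gamma^j)=0$. Hence $\gamma$ fixes $y$ as a point of $\tX$, and $\gamma=1$. This shows that $\Gamma_1/L$ acts freely on $Y$.

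Take $k$ so large that $\Gamma'=\Gamma(k)$ lies in $\Gamma_1$, and put
$$
L'=L\cap\Gamma',\qquad X'=\tX/\Gamma',\qquad W=Y/(\Gamma'/L') .
$$
Then $X'$ is a finite \'etale Galois cover of $X$, and $W$ is a compact K\"ahler manifold. The projection $\tX\to Y$ induces a holomorphic submersion $p:X'\to W$. Each fiber is a copy of $N/L'$ with a translation invariant complex structure, so it is a complex torus of positive dimension.

Since $\Phi\Gamma'\subset\Gamma'$ and $\Phi N=N$, the map $\tf$ induces \'etale endomorphisms $f'$ of $X'$ and $h$ of $W$ with $p\circ f'=h\circ p$. By \eqref{index}, the degree of $f'$ from a fiber to its image is
$$
[L':\Phi L']=|\det\Phi|=[L:\Phi L]=d .
$$
This is the full degree of $f'$, so $h$ is an automorphism.

\medskip
\noindent{\em Step 7. The projective case.}
Let $\mathcal A$ be an ample line bundle on $X'$, and let $\mathcal A_w$ be its restriction to $p^{-1}(w)$. For $x\in p^{-1}(w)$, let $\rho_x$ be the reflection $z\mapsto 2x-z$ of this fiber. The formula
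$$
x\longmapsto \rho_x^*\mathcal A_w\otimes\mathcal A_w^{-1}
$$
defines a holomorphic map $X'\to\Pic^0(X'/W)$ over $W$. Because $\mathcal A_w$ is ample, on each fiber it is an isogeny followed by a translation. So the map is finite and \'etale, and any component $W_1$ of the preimage of the zero section is a projective submanifold of $X'$ which is finite and \'etale over $W$.

For large $k$, the cover $W_2\to W$ given by the subgroup $\pi_1(W)(k)$ factors through $W_1$. Then $W_2$ is projective and $X'\times_WW_2\to W_2$ has a section, so it is an abelian scheme \cite[Theorem 6.14]{git}. The subgroup $\pi_1(W)(k)$ is characteristic in $\pi_1(W)=\Gamma'/L'$. Hence $X'\times_WW_2$ is still Galois over $X$, and $h$ lifts to an automorphism $h_2$ of $W_2$. Replacing $X'$, $W$, $f'$ and $h$ by $X'\times_WW_2$, $W_2$, $(f',h_2)$ and $h_2$ completes the proof of theorem \ref{teo}.\qed

\begin{proof}[Proof of corollary \ref{cor}]
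Here the core is constant, so $F=X$ and $\Delta=\Gamma$ in steps 2--5. Thus $\Ad(\Gamma)$ is finite and $J\fn=\fn$. Take $X'$ as in step 6. By Minkowski's lemma $\Gamma'$ centralizes $N$. So the complex torus $T=N/L'$ acts holomorphically and freely on $X'$, with quotient $W$, and $f'(t\cdot x)=\Phi(t)\cdot f'(x)$.

The map $f'$ induces an affine endomorphism of the Albanese torus $\Alb(X')=V/V_\Z$, where $V=H_1(X',\R)$, and its linear part is invertible. Let $B$ be the quotient of $\Alb(X')$ by the complex subtorus tangent to $V^1$, and let $b:X'\to B$ be the resulting map. The affine map induced on $B$ has no eigenvalue which is a unit. In particular it has a fixed point, which we take as the origin. There is a homomorphism $\beta:T\to B$ with
$$
b(t\cdot x)=b(x)+\beta(t).
$$

We check that $\beta$ is an isogeny. The closed form $\vartheta$ descends to $X'$, so $\fn=H_1(T,\R)$ injects in $V$. By step 3 its image meets $V^1$ trivially, so $\ker\beta$ is finite. The map $X'\to B/\beta(T)$ is surjective on first homology and factors through $W$, where $f'$ acts by an automorphism. So the eigenvalues on $H_1(B/\beta(T),\R)$ are units, and therefore $\beta(T)=B$.

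It follows that $b$ is a submersion. Its fibers are connected, because $b$ is surjective on fundamental groups. Put $W'=b^{-1}(0)$. The map $T\times W'\to X'$, $(t,x)\mapsto t\cdot x$, is finite and \'etale, and $f'$ lifts to $\Phi\times f'|_{W'}$. The first factor has degree $d$, so the second is an automorphism.
\end{proof}

\section{Final remarks and open problems}

The proof also describes the fundamental group of $X$ itself, with no passage to a cover. Since $\Gamma/L=G/N$, steps 1 and 6 give:

\begin{theorem}
Under the hypotheses of theorem \ref{teo}, $\pi_1(X)$ has a normal subgroup $L\cong\Z^{2k}$, $k\geq1$, such that $f_*L$ has index $\deg f$ in $L$ and $f_*$ induces an automorphism of $\pi_1(X)/L$.
\end{theorem}

The hypothesis on $K_X$ in theorem \ref{teo} cannot be replaced by the assumption that $f$ is \'etale. Let $X$ be the ruled surface obtained as the quotient of $\C\times\PP^1$ by the maps $(t,z)\mapsto(t+\lambda,z+\bar\lambda)$, $\lambda\in\Z[i]$. Then $(t,z)\mapsto(2t,2z)$ induces an \'etale endomorphism of degree four. The complement of the curve $z=\infty$ is biholomorphic to $(\C^*)^2$, so no finite \'etale cover of $X$ is fibered by complex tori. The conclusion of proposition \ref{metric} does hold in this example, and the orbits of $N$ project to real tori. This suggests:

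\begin{question}
Does proposition \ref{metric} hold for every \'etale endomorphism of a compact K\"ahler manifold?
\end{question}

In the proof of that proposition, once $f$ is known to be \'etale, pseudo-effectivity serves only to produce a nonzero measure $\mu$ with bounded density and $f^*\mu=d\,\mu$. So it would be enough to find such a measure. Our method is transcendental throughout, which leaves the following:

\begin{problem}
Decide whether the projective case of theorem \ref{teo} holds for \'etale endomorphisms of varieties of nonnegative Kodaira dimension in positive characteristic.
\end{problem}

\end{document}
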